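# The low degrees are definable in the c.e. degrees and in the degrees below 0′

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the class of low degrees is first-order definable, without parameters, in the partial order of the computably enumerable (c.e.) Turing degrees and in the partial order of the degrees below $\mathbf 0'$. In both structures it was the only jump class not known to be definable. The proof rests on a new theorem that codes an arbitrary c.e. set into a pair of jumps.

## 1. Introduction

Let $\mathcal R$ be the partial order of c.e. degrees, and let $\mathcal D(\le\mathbf 0')$ be that of the $\Delta^0_2$ degrees. In either structure the jump classes are
$$L_n=\{\mathbf x:\mathbf x^{(n)}=\mathbf 0^{(n)}\},\qquad H_n=\{\mathbf x:\mathbf x^{(n)}=\mathbf 0^{(n+1)}\}.$$

**Previous results.** Shore [9] defined the classes determined by a fixed triple jump in $\mathcal D(\le\mathbf 0')$. Nies, Shore and Slaman [6] proved that every arithmetical relation on $\mathcal R$ that is invariant under the double jump is definable. The same holds in $\mathcal D(\le\mathbf 0')$; see Shore [11]. This defines $L_n$ and $H_n$ for $n\ge2$, and an additional argument in [6] defines $H_1$.

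The class $L_1$ is not invariant under the double jump. Its definability was left open in that work and, to my knowledge, has remained open in both structures. The closest results are these.

- Slaman and Soskova [12] proved that all arithmetical relations on $\mathcal D(\le\mathbf 0')$, including $L_1$, are definable *with parameters*.
- Ganchev and Soskova [4] showed that all jump classes are definable in the local *enumeration* degrees.
- Bélanger and Shore [1] showed that the jumps of the degrees below a c.e. degree need not determine it. This blocks one natural route beyond the double jump.

The recently announced rigidity theorem [7] concerns the global structure of the Turing degrees, not these local structures.

**New results.**

**Theorem 1.** *Let $\mathcal M$ be $\mathcal R$ or $\mathcal D(\le\mathbf 0')$. A degree $\mathbf x\in\mathcal M$ is low if and only if, with quantifiers ranging over $\mathcal M$,*
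$$\forall\mathbf y_0,\mathbf y_1\ \exists\mathbf z_0,\mathbf z_1\ge\mathbf x\ \big[\mathbf z_0''=\mathbf y_0''\ \wedge\ \mathbf z_1''=\mathbf y_1''\ \wedge\ (\mathbf z_0\vee\mathbf z_1)''\le(\mathbf y_0\vee\mathbf y_1)''\big].\tag{$*$}$$
*Consequently $L_1$ is definable without parameters in $(\mathcal M,\le)$.*

Thus every jump class is definable in both structures, and their automorphisms preserve lowness. It also follows that the almost deep degrees, those c.e. degrees whose join with every low c.e. degree is low, form a definable ideal of $(\mathcal R,\le)$. This ideal is nonzero by Cholak, Groszek and Slaman [2].

The main work is the following coding theorem. Write $K=\emptyset'$.

**Theorem 2.** *For every c.e. set $C$ there are a c.e. set $W$ and sets $S_0,S_1$ c.e. in $W$ such that:*

1. *if $V$ is c.e. and each of $S_0\oplus K$, $S_1\oplus K$ is Turing equivalent to a set c.e. in $V$, then $C\le_TV$;*
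2. *$C''\not\le_TW'$.*

*The theorem holds relative to any oracle.*

Shore's non-inversion theorem [10] gives a pair satisfying (1) for $C=K$. The point here is to obtain (1) together with (2). For example, if $C$ is low$_2$, then $W$ is not high.

**Method.** Our construction resembles the coding scheme of Kučera and Slaman [5]. They code a set into locations whose soundness cannot be decided, but can be guessed using a bounding function. When a guess is refuted, the coding falls back to an enclosing level and restarts, while control of the jump is retained. Here finite "certificates" are analogous to their $\Pi^0_1$ classes, and moduli of convergence to their dominating function. The idea of playing two relatively c.e. sets against each other comes from Soare and Stob [13] and Shore [10].

## 2. Theorem 2 implies Theorem 1

We use three published results. The last two are also used in relativized form.

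**(A)** [6, 11] The relation $\mathbf u''\le\mathbf v''$ is definable without parameters in $\mathcal R$ and in $\mathcal D(\le\mathbf 0')$.

**(B)** (Robinson [8]) If $\mathbf c\le\mathbf d$ are c.e. and $\mathbf s\ge\mathbf c'$ is c.e. in $\mathbf d$, then some c.e. degree $\mathbf u\in[\mathbf c,\mathbf d]$ has $\mathbf u'=\mathbf s$.

**(C)** (Jockusch, Li and Yang [3]) For every c.e. $\mathbf a>\mathbf 0$ there is a c.e. $\mathbf c$ with $(\mathbf a\vee\mathbf c)'=\mathbf c''=\mathbf 0''$.

**Lemma 3.** *Let $\mathbf x$ be low, let $\mathbf z\ge\mathbf x$ be c.e. in $\mathbf x$, and let $\mathbf s\ge\mathbf 0''$ be c.e. in $\mathbf z'$. Then some $\mathbf u\in[\mathbf x,\mathbf z]$ has $\mathbf u''=\mathbf s$. If $\mathbf x$ and $\mathbf z$ are c.e., then $\mathbf u$ can be chosen c.e.*

*Proof.* Both $\mathbf 0'$ and $\mathbf z'$ are c.e. in and above $\mathbf z$. By (B) relative to $\mathbf z$, there is $\mathbf v\in[\mathbf 0',\mathbf z']$, c.e. in $\mathbf z$, with $\mathbf v'=\mathbf s$. Since $\mathbf v\ge\mathbf x'$, (B) relative to $\mathbf x$ gives $\mathbf u\in[\mathbf x,\mathbf z]$ with $\mathbf u'=\mathbf v$. In the c.e. case, use (B) unrelativized for this last step. ∎

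*Proof of Theorem 1.* Suppose $\mathbf x$ is low, and let $\mathbf y_0,\mathbf y_1\in\mathcal M$. By (B), there is $\mathbf z\in[\mathbf x,\mathbf 0']$ with $\mathbf z'=(\mathbf y_0\vee\mathbf y_1)'$ that is c.e. in $\mathbf x$, and is c.e. if $\mathcal M=\mathcal R$. Each $\mathbf y_i''$ is c.e. in $\mathbf z'$. Lemma 3 gives $\mathbf z_i\in[\mathbf x,\mathbf z]$ in $\mathcal M$ with $\mathbf z_i''=\mathbf y_i''$. These witness $(*)$.

Suppose $\mathbf x$ is not low. By (C) relative to $\mathbf 0'$, there is $\mathbf c$, c.e. in and above $\mathbf 0'$, with
$$(\mathbf x'\vee\mathbf c)'=\mathbf c''=\mathbf 0'''.$$
Theorem 2 relative to $\mathbf 0'$ gives $\mathbf w$, c.e. in and above $\mathbf 0'$, and $\mathbf s_0,\mathbf s_1\ge\mathbf 0''$, both c.e. in $\mathbf w$, with these properties:

- $\mathbf 0'''\not\le\mathbf w'$;
- if $\mathbf v$ is c.e. in and above $\mathbf 0'$ and both $\mathbf s_i$ are c.e. in $\mathbf v$, then $\mathbf c\le\mathbf v$.

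By (B), choose a c.e. $\mathbf y$ with $\mathbf y'=\mathbf w$. By Lemma 3, choose c.e. $\mathbf y_i\le\mathbf y$ with $\mathbf y_i''=\mathbf s_i$.

Suppose $\mathbf z_0,\mathbf z_1$ were as in $(*)$, and put $\mathbf v=(\mathbf z_0\vee\mathbf z_1)'$. Each $\mathbf s_i=\mathbf z_i''$ is c.e. in $\mathbf v$, so $\mathbf c\le\mathbf v$. Also $\mathbf x'\le\mathbf v$. Hence
$$\mathbf 0'''\le\mathbf v'\le(\mathbf y_0\vee\mathbf y_1)''\le\mathbf w',$$
a contradiction. Definability now follows from (A). ∎

The rest of the paper proves Theorem 2. The proof relativizes word for word.

## 3. Requirements and histories

### 3.1 Requirements

List all tuples $(V,F_0,F_1,\Theta_0,\Theta_1)$ consisting of a c.e. set and four Turing functionals. A tuple is **correct** if, for $i=0,1$, the functions $F_i^V$ and $\Theta_i^{S_i\oplus K}$ are total and
$$F_i^V(m,y)=S_i(m)\quad\text{whenever }y\ge\Theta_i^{S_i\oplus K}(m).$$

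Every $V$ as in Theorem 2(1) belongs to a correct tuple. Indeed, suppose $U\equiv_TS_i\oplus K$ is c.e. in $V$. Running a reduction of $S_i$ to $U$ on a $V$-computable enumeration of $U$ gives a $V$-computable approximation to $S_i$. It has a modulus computable in $U\oplus V\le_TS_i\oplus K$.

We build a sequence $T\equiv_TW$ and a set $D\le_TC''$ meeting the following requirements.

- **R** (one for each tuple): if the tuple is correct, then $C\le_TV$.
- **N** (one for each functional $\Gamma$): if $\Gamma^T$ is total, then for some $x$ it is not the case that $\lim_y\Gamma^T(x,y)=D(x)$.

By the limit lemma, this suffices.

A **certificate** for a tuple is an object $c=(i,m,\sigma,\kappa,z)$ such that $\sigma,\kappa$ are binary strings of a common length $\ell(c)>m$, $\sigma(m)=0$, and $\Theta_i^{\sigma\oplus\kappa}(m)$ converges to $z$ within $\ell(c)$ steps. Its **colour** is $i$ and its **marker** is $m=m(c)$. We say that $V$ **rejects** $c$ if $F_i^V(m,y)=1$ for some $y\ge z$. For a correct tuple:

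**(R1)** if $m\in S_i$, then $V$ rejects $c$;

**(R2)** if $\sigma\subset S_i$ and $\kappa\subset K$, then $V$ does not reject $c$.

Informally, an R-strategy puts markers into $S_0$ and $S_1$ alternately, and computes $C$ from the resulting rejections. To correct an error it withdraws a marker, forcing a change in $V$ by (R2). If a change in $K$ has refuted the certificate, it falls back to an earlier one. An N-strategy saves spare certificates and later hands them back to the R-strategies. Fallbacks then skip the interval that the N-strategy wants to preserve.

### 3.2 Histories

Use the tree $\{\infty,f\}^{<\omega}$. Nodes of length $2e$ are R-nodes for the $e$-th tuple. Nodes of length $2e+1$ are N-nodes for the $e$-th functional. Every node counts as an extension of itself. Order the nodes linearly by requiring, for every $\beta$,
$$\text{extensions of }\beta\infty\ \prec\ \beta\ \prec\ \text{extensions of }\beta f.$$
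Let $A(\nu)$ be the set of R-nodes $\alpha$ with $\alpha\infty\subseteq\nu$.

A **history** is a sequence of moves obeying the rules below. Each move carries a natural number, its **stamp**, and stamps strictly increase. The moves are grouped into **passes**, and the $n$-th pass has colour $n\bmod2$. Each pass begins with a pointer at the root. Each move either advances the pointer or ends the pass. Initially all nodes are inactive.

There are three kinds of move.

- **Start.** If the pointer is at an inactive node, activate it and end the pass. This begins a **life** of the node, which lasts until the node is deactivated.
- **Idle.** If the pointer is at an active node $\nu$, move it to $\nu f$.
- **Actions.** These are listed below. Every action of a node $\nu$ deactivates all extensions of $\nu f$ and discards their data. Place and Complete move the pointer to $\nu\infty$. All other actions end the pass. Except for Suspend, a node acts only when the pointer is at it.

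Write $S_i[h]$ for the set of markers of colour $i$ placed in the history $h$. We use a pairing function with $\langle a,n\rangle\ge\max(a,n)$.

**Actions of an R-node $\alpha$.** In each life, $\alpha$ goes through cycles $n=0,1,\dots$. Cycle $n$ consists of the following three actions, in order. Here $h$ is the history so far and $t$ is the stamp of the action.

1. **Choose.** Set $a=t$.

2. **Adopt.** This requires a pass of colour $i=(n+1)\bmod2$. For a number $m$, let $\operatorname{cert}(m)$ be the certificate $(i,m,S_i[h]{\restriction}\ell,K_t{\restriction}\ell,z)$ with least $\ell\le t$, if there is one. The action requires that both
$$d=\operatorname{cert}(\langle a,0\rangle),\qquad c=\operatorname{cert}(\langle a,\ell(d)\rangle)$$
exist. This move is their **origin**. The node $\alpha$ holds $c$ as its **next** certificate.

   The certificate $d$ is the **spare**. If the pass containing $\alpha$'s previous placement in this life ended with an order addressed to $\alpha$ (see below), then the node that made the order receives and holds $d$. Otherwise $d$ is discarded.

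3. **Place.** This requires a pass of colour $n\bmod2$. If $n>0$, then $\alpha$ places the marker of its **loaded** certificate and ceases to hold that certificate. In all cases, the next certificate becomes the loaded one. We call this move a placement even when $n=0$.

There is one further action, **Suspend**. An active, unsuspended R-node $\alpha$ may be suspended when the pointer is at $\alpha$ or at an extension of $\alpha\infty$. This counts as an action of $\alpha$, and $\alpha$ performs no more actions in that life.

**Actions of an N-node $\nu$.** The **witness** $x$ of a life of $\nu$ is the stamp of its Start move. Write $A(\nu)=\{\alpha_1\prec\dots\prec\alpha_n\}$. In each life, $\nu$ goes through rounds $r=0,1,\dots$. The **target** of round $r$ is $1$ if $r$ is even and $0$ if $r$ is odd. Round $r$ consists of the following actions, in order.

1. **Order.** Address one order to each of $\alpha_1,\dots,\alpha_n$, in this order. These are $n$ separate actions, each in a pass of colour $(r+1)\bmod2$.

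2. **Ready.** This has only the effects common to all actions.

3. **Complete.** This requires a pass of colour $r\bmod2$. It also requires some $y\in[r,t]$ such that $\Gamma^h(x,y)$ converges to the target within $t$ steps, where the oracle $h$ is the finite sequence of codes of moves so far. Each $\alpha_j$ discards its loaded certificate. In its place, $\alpha_j$ takes back from $\nu$ the spare that $\nu$ ordered from it in this round.

These rules are consistent. After an order addressed to $\alpha$, the pointer cannot re-enter the subtree at $\alpha\infty$ until $\alpha$ has adopted and placed again. So the ordering node is still active when the spare is delivered, and receives it before its own next action. If instead $\alpha$'s life ends, so does the life of the ordering node. The spares of round $r$ have colour $(r+1)\bmod2$, as do the loaded certificates they replace. Thus a marker is always placed in a pass of its own colour.

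If $P_0,P_1,\dots$ are the placements in a life of $\alpha$, then for $j\ge1$ the certificate placed by $P_j$ has its origin in that life, before $P_{j-1}$. From its origin until $P_j$ it is held by $\alpha$ or by a node extending $\alpha\infty$.

### 3.3 Properties of all histories

**Lemma 4.** *Suppose the pointer is at $\nu$ in a pass of colour $i$. Among nodes $\succ\nu$ that do not extend $\nu f$, only the nodes $\beta$ with $\beta\infty\subseteq\nu$ are active. The only certificates they hold are the loaded certificates of the nodes in $A(\nu)$, and these have colour $1-i$.*

*Proof.* Each such $\beta$ has performed Place or Complete in this pass, deactivating the extensions of $\beta f$. ∎

**Lemma 5.** *Let $p$ be a Choose or Ready action of $\nu$, and let $q$ be the next action of $\nu$ in the same life. Strictly between $p$ and $q$, no node $\prec\nu$ acts or receives a certificate.*

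*Proof.* An action of a node $\beta$ with $\beta f\subseteq\nu$ would end $\nu$'s life. Every other node $\prec\nu$ extends $\beta\infty$, where $\beta$ is such a node or is $\nu$. It can act only if $\beta$ has acted in the same pass. Since $p$ ends a pass, no node $\prec\nu$ acts.

A node that receives a certificate through Complete has acted in the same pass. So it remains to consider a spare sent to some $\mu\prec\nu$ by some $\beta\in A(\mu)$. Since $\beta$ acts, $\mu\prec\nu\prec\beta$, and therefore $\nu$ extends $\beta\infty$. Thus $\beta$ placed in the pass of $p$. The order being filled must then have been made by $\mu$ at the end of that pass or a later one, which is impossible. ∎

**Lemma 6.** *If $(i,m,\sigma,\kappa,z)$ is held at the end of a finite history $h$, then $\sigma\subset S_i[h]$.*

*Proof.* We first prove the following invariant.

> Let $d,c$ be held certificates of the same colour. Suppose that the holder of $d$ is $\prec$ the holder of $c$, or that one N-node holds both and received $d$ first. Then $\ell(d)\le m(c)$.

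An R-node holds at most one certificate of each colour. Only Adopt and Complete can threaten the invariant.

Suppose $\alpha$ adopts $d,c$ of colour $i$. By Lemma 4, all other certificates of colour $i$ held afterwards belong to nodes $\prec\alpha$. By Lemma 5, they were adopted before $\alpha$'s Choose move. So their lengths are less than its stamp $a$, and hence less than both new markers. Also $\ell(d)\le m(c)$.

If $d$ goes to $\nu$, we must also check that no $\mu$ with $\nu\prec\mu\prec\alpha$ holds a certificate of colour $i$. This was true just after $\nu$'s order, by Lemma 4. Such a $\mu$ extends $\alpha\infty$, and the pointer has not entered that subtree since. So $\mu$ could only have received a spare, from a node in $A(\alpha)\cup\{\alpha\}$. All these nodes placed in the pass of $\nu$'s order, and $\mu$ made no order in that pass or later. Hence $\mu$ has received nothing.

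Suppose next that $\nu$ performs Complete. By Lemma 4, the only certificates held afterwards by nodes $\succ\nu$ are $\nu$'s former spares. They go to $\alpha_1\prec\dots\prec\alpha_n$ in the order in which $\nu$ received them. The invariant is again preserved.

Now $\sigma\subset S_i[h]$ holds when a certificate is adopted. When $\alpha$ places a certificate $c$ of colour $i$, every certificate $d$ of colour $i$ that remains held belongs to a node $\prec\alpha$, by Lemma 4. Thus $\ell(d)\le m(c)$, and the placement does not affect $d$. ∎

## 4. The construction

We compute finite histories $h_0=\emptyset,h_1,\dots$, where $h_t$ is the history at the beginning of stage $t$. At stage $t$ we may delete a final segment, and we may append one move with stamp $t$. The state of every node is always the one determined by the present history. In particular, deleting moves undoes their effects.

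A deleted move never returns. If a move belongs to both $h_s$ and $h_t$, then the initial segment ending with it is unchanged between these stages.

**Axioms.** Suppose the R-node $\alpha$ is active at the end of $h_s$, and its current life contains at least $k+2$ placements. Let $P_0,\dots,P_{k+1}$ be the first $k+2$, and let $c_j$ be the certificate placed by $P_j$ for $j\ge1$.

We call $(\alpha,k,s)$ an **axiom** of this life if $V_s$ rejects each of $c_1,\dots,c_{k+1}$, with a witness $y\le s$ and within $s$ steps. Take the least such witnesses, and let $u$ be the largest use of these computations. The axiom asserts that $C(k)=C_s(k)$. Only finitely many axioms arise at each stage.

At a stage $t\ge s$, the axiom is:

- **in force** if $V_t{\restriction}u=V_s{\restriction}u$, $P_0\in h_t$, and its life is still current at the end of $h_t$;
- **wrong** if $C_t(k)\ne C_s(k)$;
- **broken** if $P_j\notin h_t$ for some $j\in[1,k+1]$. Its **support** is then $c_j$ for the least such $j$.

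An adopted certificate is **refuted** at stage $t$ if $\kappa\not\subset K_t$. Refutation is permanent. An R-node is **blocked** if it has a broken axiom in force whose support is not refuted.

**Requests.** The following moves of $h_t$ are requested for deletion at stage $t$.

- **(a)** The placement $P_{k+1}$ of an axiom that is in force, wrong and unbroken.
- **(b)** The origin of the support of an axiom that is in force, wrong and broken, if that support is refuted. This origin is in $h_t$, because it precedes $P_{j-1}$.
- **(c)** A suspension in the current life of an active R-node that is not blocked.

**Stage $t$.** Let $\nu$ be the position of the pointer after $h_t$. Apply the first applicable rule.

1. If some move is requested, delete the earliest requested move and all later moves. If that move was an adoption or a placement, append Idle in its place.
2. If some unsuspended R-node in $A(\nu)\cup\{\nu\}$ is blocked, suspend the shortest such node.
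3. Append the **due** move. This is Start if $\nu$ is inactive. Otherwise it is the next action of $\nu$'s cycle or round if that action is possible, and Idle if it is not.

## 5. Verification

### 5.1 The limit history

**Lemma 7.** *The histories $h_t$ converge, position by position, to an infinite history $T$.*

*Proof.* Suppose the initial segment $g$ is never again deleted, and consider the next position. Whenever it is empty, it is filled at the next stage. A move there is deleted only if it is itself requested. If it is not a suspension, then it is permanent or is replaced by a permanent Idle. So it suffices to rule out infinitely many suspensions in this position.

Suppose there are infinitely many, and let $\alpha$ be the longest node suspended there infinitely often. Take a stage $t$, after all suspensions there of longer nodes, at which a suspension of $\alpha$ there is deleted. Then $\alpha$ is not blocked at $t$.

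From $t$ on, the position is empty or contains a suspension of a node in $A(\alpha)\cup\{\alpha\}$. While such a suspension is present, the life of $\alpha$ that is current in $g$ cannot place. So from $t$ on, the placements of this life in the history are exactly those in $g$.

Consequently, new axioms of this life are never broken, and old axioms keep their broken or unbroken status and their supports. An old axiom that was not in force at $t$ had lost its $P_0$ or its $V$-computation, and never regains it. Thus this life is never blocked again, a contradiction. ∎

Let $W$ be the set of stamps of deleted moves, and let $S_i=S_i[T]$. Then $W$ is c.e., $T\equiv_TW$, and each $S_i$ is c.e. in $W$.

Call $t$ a **true stage** if $h_t\subset T$. Every finite initial segment of $T$ is $h_t$ for some true stage $t$, and nothing is requested at a true stage. The proof of Lemma 7 also shows:

**(†)** If the move following $g$ in $T$ is not a suspension, then the due move was appended at some stage $t$ with $h_t=g$. That due move belongs to $T$ unless it is itself requested later.

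Each pass is finite, so $T$ has infinitely many passes. Define the **true path** by following $\nu\infty$ if $\nu$ performs Place or Complete infinitely often in $T$, and following $\nu f$ otherwise.

Every node $\nu$ on the true path has a final, unending life in $T$, and the pointer reaches it in infinitely many passes of each colour. This follows by induction on $\nu$. Nodes in $A(\nu)$ place infinitely often, so they are not suspended in their final lives. If $\nu$ exits through $\infty$ infinitely often, these exits alternate in colour, and $\nu\infty$ is deactivated only when $\nu$ is. Otherwise $\nu$ acts only finitely often, and almost all moves made with the pointer at $\nu$ are Idle.

### 5.2 The R-requirements

**Lemma 8.** *Suppose a life of $\alpha$ has infinitely many placements in $T$. Then each axiom of that life is both wrong and in force at only finitely many true stages.*

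*Proof.* Suppose some axiom is a counterexample. Then $P_0\in T$ and $V_s{\restriction}u\subset V$. At all late stages, each $P_j$ is in the history exactly if it is in $T$. Since there are no requests at true stages, the axiom is eventually broken, with a fixed support that is never refuted. Hence $\alpha$ is blocked at every late stage at which this life is current. Rule 2 then prevents further placements in this life, a contradiction. ∎

**Lemma 9.** *If an R-node $\alpha$ on the true path has a correct tuple, then its final life has infinitely many placements in $T$.*

*Proof.* Suppose not.

*Case 1: the final life is not suspended in $T$.* Then it waits forever for one action of some cycle $n$. We apply (†) to a long initial segment $g$ of $T$, with the pointer at $\alpha$ in a pass of the required colour. It suffices to show that the awaited action is due and is never requested.

If the action is Choose, this is immediate.

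Suppose it is Adopt. The number $a$ is fixed, and no number $\langle a,j\rangle$ is in $S_i$. Since $\Theta_i^{S_i\oplus K}$ is total, the two certificates defined from the actual sets $S_i$ and $K$ exist. If $g$ is long enough, the due move adopts these certificates. They are never refuted, so the move is never requested.

Suppose it is Place. This move is due. It can be requested only if $n\ge1$, and only by a wrong axiom with $k=n-1$ that arises after the move is made. If $g$ is long enough, $C(n-1)$ has already settled, so there is no such axiom.

*Case 2: the final life is suspended in $T$.* The suspension is never requested, so $\alpha$ is blocked at all late true stages. Axioms of this life that arise after the suspension mention only permanent placements, and are never broken. Hence one of the finitely many earlier axioms, say $(\alpha,k,s)$, blocks $\alpha$ at infinitely many true stages.

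For this axiom, $V_s{\restriction}u\subset V$ and $P_0\in T$. Let $j$ be least with $P_j\notin T$, and write $c_j=(i,m,\sigma,\kappa,z)$. Then $V$ rejects $c_j$, and $\kappa\subset K$. We show that $\sigma\subset S_i$, contradicting (R2).

Let $g$ consist of the moves of $T$ with stamp less than $s$. It is an initial segment of $h_s$ that contains $P_{j-1}$ but not $P_j$. So at the end of $g$, the certificate $c_j$ is held by $\alpha$ or by a node extending $\alpha\infty$.

The axiom blocks $\alpha$ at every true stage $t\ge s$, and every action of $T$ after $g$ is appended at such a stage. By Rule 2, none of these actions is a placement by $\alpha$. Nor is any of them an action of a node extending $\alpha\infty$. Indeed, if the pointer is in that subtree, then $\alpha$ has placed in the present pass and is unsuspended, so Rule 2 suspends $\alpha$ or a shorter node.

The life of $\alpha$ never ends in $T$. It follows that, after $g$, the certificate $c_j$ is never placed, transferred or discarded in $T$. It is held forever, and Lemma 6 gives $\sigma\subset S_i$. ∎

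**Lemma 10.** *Every R-requirement is met.*

*Proof.* Let $\alpha$ be the node on the true path for a correct tuple. Fix the first placement $P_0$ of its final life in $T$. Given $k$, use $V$ to search for an axiom $(\alpha,k,s)$ with this $P_0$ and with $V_s{\restriction}u\subset V$. Output $C_s(k)$.

By Lemma 9, the placements $P_0,\dots,P_{k+1}$ exist in $T$. By (R1), $V$ rejects the certificates they place. Since the functions $F_i^V$ are total, the least witnesses and their computations settle. So every sufficiently late true stage supplies such an axiom, and the search halts.

If the output were incorrect, the axiom found would be wrong and in force at all late true stages. This contradicts Lemma 8. ∎

### 5.3 The N-requirements

Call a stage $t$ **$x$-good** if, at the end of $h_t$, some active N-node $\nu$ has witness $x$ and is in an odd round, and the following hold, where $b$ is the stamp of its most recent Complete action:

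- $C_t{\restriction}b=C{\restriction}b$;
- no axiom $(\beta,k,s)$ with $\beta\in A(\nu)$ and $k<b$ is both wrong and in force at $t$.

This relation is computable in $C$. Therefore
$$D=\{x:\text{only finitely many stages are }x\text{-good}\}$$
is computable in $C''$.

**Lemma 11.** *Every N-requirement is met.*

*Proof.* Suppose $\Gamma^T$ is total. Let $\nu$ be its node on the true path, and let $x$ be the witness of its final life.

If this life completes infinitely many rounds in $T$, then $\Gamma^T(x,y)$ takes each of the values $0$ and $1$ for arbitrarily large $y$. So it has no limit.

Otherwise the life has a last round $r$. Actions of N-nodes are never requested. By (†), the Ready action $p$ of round $r$ occurs in $T$. Again by (†), $\Gamma^T(x,y)$ differs from the target for every $y\ge r$, since otherwise the round would be completed. It therefore suffices to prove that $D(x)$ equals the target.

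*Suppose $r$ is odd.* At late true stages, $b$ is constant and $C{\restriction}b$ has settled. Only finitely many axioms with $k<b$ are ever wrong, since they must arise before $C{\restriction}b$ settles. Every $\beta\in A(\nu)$ places infinitely often in its final life. By Lemma 8, all sufficiently late true stages are $x$-good. Thus $D(x)=0$, as required.

*Suppose $r$ is even.* We show that no stage $t$ greater than the stamp of $p$ is $x$-good. This gives $D(x)=1$.

Suppose such a $t$ is $x$-good, with bound $b$. Then $h_t$ contains a Complete action $q$ for round $r$, with stamp at most $b$. Since $q\notin T$, it is deleted at some stage $t'\ge t$. Let $o$ be the earliest move requested at $t'$. Since $p$ is permanent and $q$ is never itself requested, $o$ lies strictly between $p$ and $q$.

The move $o$ is an action of an R-node $\beta$, in a life that is current in $h_{t'}$ and hence just after $q$. By Lemma 5, $\beta\succ\nu$. By Lemma 4, $\beta\in A(\nu)$. This life placed in the pass of $q$, so $o$ is not a suspension. Hence $o$ is requested by an axiom $(\beta,k,s)$ that is wrong and in force at $t'$.

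First suppose $k<b$. Since $C_t(k)=C(k)$, we have $s<t$, and the axiom was already wrong at $t$. It was also in force at $t$. Indeed, its $V$-computation and its $P_0$ survive from $s$ to $t'$, and its life is current in $h_t$ because the life of $\nu$ is. This contradicts the goodness of $t$.

Now suppose $k\ge b$. The history $h_s$ has at least $k+2$ moves, so $b<s\le t'$ and $q\in h_s$. There are at most $b+1$ moves up to and including $q$, so $P_{k+1}$ comes after $q$. The request for $o$ is therefore not of type (a).

So $o$ is the origin of the support $c_j$. Since $P_j\notin h_{t'}$ and $q\in h_{t'}$, the placement $P_j$ comes after $q$ in $h_s$. Thus $c_j$ is held just after $q$.

But every certificate held just after $q$ has its origin before $p$. For holders $\prec\nu$, this follows from Lemma 5. By Lemma 4, the only other certificates held are the spares just handed back by $\nu$, and $\nu$ received these before $p$. This contradicts the fact that $o$ comes after $p$. ∎

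Lemma 10 gives Theorem 2(1). Lemma 11 gives $D\not\le_TW'$, and since $D\le_TC''$, Theorem 2(2) follows. This completes the proofs of Theorems 2 and 1.
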